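\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\lieg}{\mathfrak{g}}
\newcommand{\lieh}{\mathfrak{h}}
\newcommand{\liem}{\mathfrak{m}}
\newcommand{\liet}{\mathfrak{t}}
\newcommand{\liel}{\mathfrak{l}}
\newcommand{\Sp}{\mathrm{Sp}}
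\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Pl}{Pl}

\begin{document}

\title[Volumes of the moduli of $G$-Higgs bundles]{Volumes of the moduli of $G$-Higgs bundles\\ and the Plancherel measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Witten's volume formula from compact groups to every connected real semisimple Lie group $G$ with finite centre. The symplectic volume of the moduli space of $G$-Higgs bundles, weighted by $e^{-tf}$ where $f$ is the Hitchin function, is a sum over the irreducible representations of a maximal compact subgroup. For linear $G$ we prove that, as $t\to0$, each term is governed by the Plancherel measure near the tempered representation attached to it by Vogan. The terms which stay bounded recover the formal degrees of the discrete series. In particular, this gives the volume growth of the moduli space of representations of a surface group in $G$.
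\end{abstract}

\maketitle

\section{Introduction}

Fix a compact Riemann surface $X$ of genus $g\geq2$ and a connected real semisimple Lie group $G$ with finite centre $Z$ and maximal compact subgroup $H$. The moduli space $\M_G$ of $G$-Higgs bundles is homeomorphic to the moduli space of reductive representations of $\pi_1X$ in $G$. It carries Goldman's symplectic form $\omega$ and the proper Hitchin function $f$, which is the energy of the equivariant harmonic map to $G/H$. Since \cite{hitchin}, the local minima of $f$ have been used to count the components of $\M_G$. This is how Garc\'ia-Prada and Oliveira \cite{GO} proved that $\M_{\Sp(2p,2q)}$ is connected. Here we determine the entire distribution of $f$ with respect to the symplectic volume, for all $G$ at once.

For compact $G$ we have $f=0$, and Witten's formula \cite{witten,liu} reads
\[
\vol(\M_G)=|Z|\sum_{\pi\in\widehat G}\Big(\frac{\dim\pi}{\vol G}\Big)^{2-2g}.
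\]
The number in brackets is the Plancherel measure of the point $\pi$. For non-compact $G$ neither side makes sense, since the volume is infinite and the Plancherel measure has a continuous part. We consider instead, for $t>0$ and for each topological type $d\in\pi_1G$,
\[
V_d(t):=\int_{\M_{G,d}}e^{-tf}\,\frac{\omega^n}{n!},\qquad n=(g-1)\dim G .
\]

Let $\lieg=\lieh\oplus\liem$ be the Cartan decomposition and $T\subset H$ a maximal torus, of dimension $r$. Let $R$ be the set of roots of $H$, $\rho$ the half-sum of the positive ones, and $\Pi$ the list of all weights of $T$ on $\liem^\CC$, with multiplicities. All metrics come from the Killing form. For a dominant weight $\mu$, the equation
\begin{equation}\label{eq:bethe}
\Psi_t(x):=x+\frac1{2\pi}\sum_{\beta\in\Pi}\arctan\Big(\frac{\beta(x)}t\Big)\,\beta=\mu+\rho
\end{equation}
has a unique solution $x$. Define $D_t(\mu)>0$ by
\begin{equation}\label{eq:D}
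D_t(\mu)^2:=\frac{\prod_{\alpha\in R}|\alpha(x)|\ \prod_{\beta\in\Pi}\big(t^2+\beta(x)^2\big)^{1/2}}
{(2\pi)^{\dim G-r}\,\vol(T)^2\,\det\Psi_t'(x)} .
\end{equation}
If $G$ is compact, $D_t(\mu)$ is the dimension of the representation of highest weight $\mu$ divided by $\vol G$. For a unitary character $\chi$ of $\pi_1G=\pi_1H$, let $P_\chi$ be the set of highest weights of the irreducible representations of the universal cover of $H$ on which $\pi_1H$ acts by $\chi$.

Our first result is the following.

\begin{theoremA}
For every $t>0$ and every unitary character $\chi$ of $\pi_1G$,
\[
\sum_{d\in\pi_1G}\chi(d)\,V_d(t)=|Z|\sum_{\mu\in P_\chi}D_t(\mu)^{2-2g}.
\]
\end{theoremA}

The definition of $D_t(\mu)$ does not mention the representations of $G$. Nevertheless, these numbers are as closely tied to the Plancherel measure $\Pl$ as in the compact case. Suppose that $G$ is linear. By a theorem of Vogan, taking the lowest $H$-type is a bijection from the irreducible tempered representations of $G$ with real infinitesimal character onto $\widehat H$. So for $\chi=1$ the sum above runs over these representations $\pi_\mu$. Let $\widehat G_\mu$ be the set of all irreducible tempered representations having $\mu$ as a lowest $H$-type. Each of them has a continuous parameter $\nu$, and $\pi_\mu$ is the one with $\nu=0$.

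\begin{theoremB}
Let $G$ be linear and $\mu\in\widehat H$. As $t\to0$,
\[
D_t(\mu)\asymp\Pl\big\{\pi\in\widehat G_\mu\;:\;|\nu_\pi|^2\leq t\big\}.
\]
If $\pi_\mu$ is in the discrete series, then $D_t(\mu)$ converges to its formal degree. Otherwise $D_t(\mu)$ converges to zero.
\end{theoremB}

Here $\asymp$ means that the ratio is bounded above and below by positive constants.

To prove Theorem A we first express $V_d(t)$ as a limit of indices of high powers of the determinant line bundle. This needs some care, because $\M_G$ is singular, is not compact, and may have components of unexpected dimension. The indices are given by the theorem of Teleman and Woodward \cite{TW} as formal power series. A convexity argument turns these series into convergent sums whose limit can be controlled. For Theorem B we show that the solution of \eqref{eq:bethe} converges to Vogan's parameter $\lambda(\mu)$. The convergence takes place at two speeds, $t$ and $\sqrt t$, in directions determined by a face of the zonotope spanned by $\Pi$. The same face turns out to govern the large time behaviour of Bismut's formula \cite{bismut} for the heat kernel of $G/H$.

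In terms of representations of $\pi_1X$ we obtain the following consequence. Let $\delta(G)$ be the real rank of $G$ plus the number of indivisible restricted roots.

\begin{theoremC}
Let $G$ be linear. The classes of representations of $\pi_1X$ in $G$ with energy at most $A$ have symplectic volume asymptotic to $C\,A^{(g-1)\delta(G)}$ as $A\to\infty$. The constant $C>0$ is a convergent sum over those $\pi_\mu$ at which the Plancherel measure vanishes to the highest order.
\end{theoremC}

We close with the relation to earlier work. For complex $G$, a formula of the shape of Theorem A was predicted on physical grounds by Moore, Nekrasov and Shatashvili \cite{MNS}. Chiarello, Hausel and Szenes \cite{CHS} recovered it for the smooth moduli space in rank two, and Cao \cite{cao} studies volume asymptotics of Hitchin moduli spaces by localisation. Gukov and Pei \cite{GP} observed that the prediction of \cite{MNS} is the large level limit of their equivariant Verlinde formula, which was then proved in \cite{AGP,HL}. The index formula on the stack of Higgs bundles for a real group is due to Hausel, Mellit and Pei \cite{HMP}. The comparison with the semistable locus follows Halpern-Leistner \cite{HL} (see also \cite{HLH}). We claim no novelty for these index computations. Solving Bethe equations by convexity goes back to Yang and Yang \cite{YY}. The relation between the large time behaviour of Bismut's formula and lowest $H$-types was found by Shen, Song and Tang \cite{SST}, and we include a proof of the estimate that we need. To our knowledge, Theorem A in this generality and its link with the tempered dual are new.

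\section{$G$-Higgs bundles}

Let $\theta$ be the Cartan involution and $B$ the Killing form. The inner product $-B(\cdot,\theta\,\cdot)$ defines the Haar measures of $G$ and $T$ and the metric of $G/H$. Let $K$ be the canonical bundle of $X$.

\begin{definition}
A \emph{$G$-Higgs bundle} on $X$ consists of a holomorphic principal $H^\CC$-bundle $E$ and a section $\varphi\in H^0(E(\liem^\CC)\otimes K)$. Its \emph{topological type} is the class $d\in\pi_1H$ of $E$.
\end{definition}

Put $\liet=i\,\mathrm{Lie}(T)$ and $\Lambda=\{\xi\in\liet:\exp(2\pi i\xi)=1\}$. Then $\vol(T)=(2\pi)^r\covol(\Lambda)$, and $\pi_1H$ is the quotient of $\Lambda$ by the coroot lattice. Let $W$ be the Weyl group of $H$. The list $\Delta:=R\sqcup\Pi$ has $\dim G-r$ entries. We identify $\liet$ with its dual by the Killing form
\[
\langle x,y\rangle=\sum_{\gamma\in\Delta}\gamma(x)\gamma(y).
\]
The non-zero entries of $\Delta$ form a possibly non-reduced root system spanning $\liet$, with multiplicities invariant under its Weyl group. Fix simple roots $\gamma_1,\dots,\gamma_r$ for it, and let $\Lambda_{\ad}$ be the lattice on which they are integral. Then $Z\cong\Lambda_{\ad}/\Lambda$. The list $\Pi$ is symmetric, and $\Pi^+$ will denote a choice of one entry from each pair $\pm\beta\neq0$. In this notation, $P_\chi$ is the set of dominant $\mu\in\liet$ such that $e^{2\pi i\langle\mu,d\rangle}=\chi(d)$ for all $d\in\Lambda$.

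The derivative
\begin{equation}\label{eq:hess}
\Psi_t'(x)=1+\frac1{\pi}\sum_{\beta\in\Pi^+}\frac{t}{t^2+\beta(x)^2}\,\beta\otimes\beta
\end{equation}
is symmetric and at least $1$. So $\Psi_t$ is the gradient of a uniformly convex function, and it is a $W$-equivariant diffeomorphism of $\liet$. Hence \eqref{eq:bethe} has a unique solution, and this solution lies on no wall of $W$. Thus $D_t(\mu)$ is well defined and positive.

\section{Moduli spaces}

\subsection{Stability and smooth points}

We refer to \cite{GGM,schmitt} for the following facts. A $G$-Higgs bundle is semistable if and only if the Higgs vector bundle $(E(\lieg^\CC),\ad\varphi)$ is. The semistable objects form a stack of finite type with a quasi-projective good moduli space $\M_G=\bigsqcup_d\M_{G,d}$. Non-abelian Hodge theory identifies $\M_G$ with the space of conjugacy classes of reductive representations of $\pi_1X$ in $G$.

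Let $\M^\circ\subset\M_G$ consist of the representations with centraliser $Z$, that is, of the stable Higgs bundles with automorphism group $Z$ and no obstruction space. It is Zariski open and smooth of complex dimension $n$. By definition, $V_d(t)$ is the integral over $\M^\circ\cap\M_{G,d}$.

\begin{lemma}\label{lem:dim}
The complement of $\M^\circ$ has complex dimension less than $n$.
\end{lemma}

\begin{proof}
Stratify the complement by the conjugacy class of the centraliser $S\supsetneq Z$, and put $\liel=\lieg^S\neq\lieg$. By the slice theorem, the stratum has real dimension at most
\[
\dim H^1(\pi_1X,\liel)=(2g-2)\dim\liel+2\dim\mathfrak z,\qquad\mathfrak z:=H^0(\pi_1X,\liel).
\]
The algebra $\mathfrak z=\mathrm{Lie}(S)^S$ is abelian, consists of semisimple elements and centralises $\liel$. Its non-zero weights on $\lieg^\CC$ span its dual and come in opposite pairs. So $2\dim\mathfrak z\leq\dim\lieg-\dim\liel$. Since $2g-2>1$, the displayed number is less than $2n$.
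\end{proof}

\subsection{The determinant line bundle}\label{sec:det}

Let $\cL=\det R\Gamma(X,E(\lieg^\CC))^{-1}$. The adjoint representation defines a finite morphism from $\M_G$ to the moduli space of $\SL(\lieg^\CC)$-Higgs bundles. The latter is projective over its Hitchin base, and its determinant bundle is ample \cite{nitsure,simpson}. So $\M_G$ is projective over an affine space, and $\cL$ descends to an ample line bundle on it. Scaling $\varphi$ gives an action of $\CC^*$ on $(\M_G,\cL)$, with positive weights on the coordinates of the affine space.

By the Hitchin--Kobayashi correspondence \cite{hitchin,GGM}, $\M_G$ is the K\"ahler quotient by the gauge group of the space of holomorphic pairs formed by an $H$-connection and a Higgs field. The K\"ahler form on $\M^\circ$ is Goldman's form $\omega$, given up to sign by $\int_XB(a\wedge b)$ on $H^1(\pi_1X,\lieg)$ \cite{goldman}. We normalise the Hitchin function as
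\[
f=\|\varphi\|_{L^2}^2=\tfrac12\|\varphi+\varphi^*\|_{L^2}^2,
\]
which is the energy of the harmonic map. Give $\cL$ the Quillen metric multiplied by $e^{-f/2\pi}$. This metric is gauge invariant, so it descends to a continuous metric over $\M_G$. By Quillen's curvature formula \cite{quillen}, its Chern form on $\M^\circ$ is $\omega/4\pi^2$, and the moment map of the circle action is $f/2\pi$.

\subsection{The stack of all Higgs bundles}

Let $\Bun$ be the stack of $H^\CC$-bundles, and let $\fM=\bigsqcup_d\fM_d$ be the derived stack of all $G$-Higgs bundles. It is quasi-smooth. By Serre duality it is the relative spectrum over $\Bun$ of $\Sym\big(R\Gamma(X,E(\liem^\CC))[1]\big)$. For a $\CC^*$-equivariant complex we write
\[
\mathrm{Ind}_u=\sum_ju^j\sum_i(-1)^i\dim\big(\text{weight $j$ part of }H^i\big).
\]

Call a vector bundle $\cF$ on $\Bun$ \emph{neutral} if, whenever $E$ is reduced to a connected reductive subgroup containing $T^\CC$, the centre of that subgroup acts trivially on the fibre $\cF_E$. In particular $Z$ acts trivially on $\cF$.

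\begin{lemma}\label{lem:ss}
If $\cF$ is neutral and $k$ is large, restriction gives an isomorphism
\[
R\Gamma(\fM,\cL^k\otimes\cF)\cong R\Gamma(\fM^{ss},\cL^k\otimes\cF).
\]
\end{lemma}

\begin{proof}
We use the quantisation theorem in the form given in \cite[\S2.1]{HL}. Consider a quasi-smooth stack with a $\Theta$-stratification. On the centre of each unstable stratum, let $\eta$ be the weight of the determinant of the positive weight part of the cotangent complex. If the weights of a perfect complex on every such centre are less than $-|\eta|$, then its cohomology is unchanged by restriction to the semistable locus.

For the complex adjoint group, the Harder--Narasimhan strata of the stack of Higgs bundles form a $\Theta$-stratification \cite[\S1]{HL}. The Harder--Narasimhan reduction is canonical, also in families. For a Higgs bundle induced from $(E,\varphi)$ it is therefore $\theta$-invariant. Hence it comes from a reduction of $E$ to the parabolic subgroup of $H^\CC$ defined by a rational $\tau\in\liet$, and $\fM$ inherits a $\Theta$-stratification.

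At a point of the centre of an unstable stratum, $E(\lieg^\CC)$ is the direct sum of the weight spaces $\lieg_\ell=\lieh_\ell\oplus\liem_\ell$ of $\tau$. These are semistable Higgs bundles, and we normalise $\tau$ so that $\lieg_\ell$ has slope $\ell$. Slopes have bounded denominators, so $|\tau|$ is bounded away from zero. The weight of $\cF$ is zero, and that of $\cL$ is $-\sum_\ell\ell\,\chi(X,\lieg_\ell)=-|\tau|^2$. The slopes of the direct summands $\lieh_\ell$ and $\liem_\ell$ differ from $\ell$ by a bounded amount \cite{nitsure}. Up to sign, $\eta$ is the sum of
\[
\ell\,\big(\chi(X,\lieh_\ell)-\chi(X,\liem_\ell\otimes K)\big)
\]
over the $\ell$ of one sign. So $|\eta|\leq C|\tau|^2$ with $C$ independent of the stratum, and any $k>C$ will do.
\end{proof}

\section{The Hitchin functional and the volume formula}

\subsection{From indices to volumes}

\begin{proposition}\label{prop:volume}
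Let $\cF$ be a neutral vector bundle of rank $m$ on $\Bun_d$, and put $u=e^{-2\pi t/k}$. For large $k$ the series $\mathrm{Ind}_u(\fM_d,\cL^k\otimes\cF)$ has polynomially bounded coefficients, and
\[
\lim_{k\to\infty}k^{-n}\,\mathrm{Ind}_u(\fM_d,\cL^k\otimes\cF)=m\,(2\pi)^{-2n}\,V_d(t).
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:ss} we may restrict to $\fM_d^{ss}$ and push forward to $\M_{G,d}$. As $\fM_d^{ss}$ is quasi-smooth and of finite type, the direct image of $\cF$ is a bounded complex with coherent cohomology. Over $\M^\circ$ the stack is a smooth $Z$-gerbe, so the direct image is a vector bundle of rank $m$ there. Twisting by a character of $\CC^*$ does not affect the limit. By d\'evissage and Lemma \ref{lem:dim}, it is therefore enough to treat the structure sheaf of an irreducible invariant subvariety $Y\subset\M_G$.

The higher cohomology of $\cL^k|_Y$ vanishes for large $k$. Put
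\[
N(k,A)=\sum_{j\leq kA}\dim H^0(Y,\cL^k)_j .
\]
The section ring of $Y$ is a finitely generated bigraded domain of dimension $\dim Y+1$, with $j\geq0$. Hence $N(k,A)\leq C\,(k(1+A))^{\dim Y}$. This settles the case $\dim Y<n$. For $\dim Y=n$, it reduces the proposition, by dominated convergence, to
\begin{equation}\label{eq:cut}
\lim_{k\to\infty}k^{-n}N(k,A)=\int_{Y\cap\M^\circ\cap\{f<2\pi A\}}\frac{(\omega/4\pi^2)^n}{n!}.
\end{equation}
By monotonicity we may take $A$ rational and different from the finitely many values of $f/2\pi$ at fixed points.

We use the symplectic cut \cite{lerman}. The sections counted by $N(k,A)$ are the invariant sections on $Y\times\CC$, for the diagonal action and the linearisation shifted by $A$. So the left side of \eqref{eq:cut} is $(\cL_A)^n/n!$, where $(Y_A,\cL_A)$ is the projective quotient of $Y\times\CC$.

The continuous function $f/2\pi+|z|^2$ on $Y\times\CC$ is the moment map of the product metric, and it is non-decreasing along $\RR_{>0}$-orbits, because both statements hold on a dense open set. By the Hilbert--Mumford criterion, the semistable orbits are those meeting its level set at $A$. This level set is compact and maps onto $Y_A$, so the metric descends to a continuous metric on $\cL_A$. The domain of integration in \eqref{eq:cut} is identified with a Zariski open subset of $Y_A$, on which the Chern form of this metric is $\omega/4\pi^2$. A continuous metric which is semipositive on a dense Zariski open set is plurisubharmonic on a resolution of $Y_A$. Its Monge--Amp\`ere measure gives no mass to proper subvarieties and has total mass $(\cL_A)^n$ \cite{BT}. This proves \eqref{eq:cut}.
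\end{proof}

\subsection{The index formula}

For $k\geq1$ and real $u$ with $|u|<1$, write $z_\beta=ue^{2\pi i\beta(\xi)}$ and define
\begin{align*}
\Phi(\xi)&=k\xi+\sum_{\alpha\in R^+}\alpha(\xi)\,\alpha-\frac1{2\pi}\sum_{\beta\in\Pi}\arg(1-z_\beta)\,\beta,\\
\Theta(\xi)&=\frac{\covol(\Lambda)^2\,\det\Phi'(\xi)}{\prod_{\alpha\in R}|1-e^{2\pi i\alpha(\xi)}|\ \prod_{\beta\in\Pi}|1-z_\beta|}.
\end{align*}
Call $\xi\in\liet$ \emph{regular} if $\alpha(\xi)\notin\ZZ$ for all $\alpha\in R$. We have
\begin{equation}\label{eq:Phi'}
\Phi'(\xi)=k+\sum_{\alpha\in R^+}\alpha\otimes\alpha+\sum_{\beta\in\Pi}\mathrm{Re}\Big(\frac{z_\beta}{1-z_\beta}\Big)\beta\otimes\beta\ \geq\ k-\tfrac12,
\end{equation}
because the real parts exceed $-\frac12$ and $\sum_\beta\beta\otimes\beta\leq1$. So $\Phi$ is a diffeomorphism, and $\Phi^{-1}(v)$ is real analytic in $u\in(-1,1)$. The map $\Phi$ commutes with $W$, and its non-linear part is $\Lambda_{\ad}$-periodic. It therefore sends each affine wall $\alpha(\xi)=j$, $j\in\ZZ$, to a hyperplane which does not depend on $u$ and on which $\langle\cdot,\alpha^\vee\rangle$ is a constant in $\frac12\ZZ$. In particular, the regularity of $\Phi^{-1}(v)$ does not depend on $u$.

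Suppose first that $\pi_1H$ is torsion-free. The theorem of Teleman and Woodward \cite{TW}, applied to the symmetric algebra above, is the identity of power series
\begin{equation}\label{eq:TW}
\mathrm{Ind}_u(\fM,\cL^k)=\frac1{|W|}\sum_{\substack{\xi\in\liet/\Lambda\ \text{regular}\\ \Phi(\xi)-\rho\in\Lambda^*}}\Theta(\xi)^{g-1}.
\end{equation}
See \cite[Theorem 5.1]{HMP}; our signs are those of \cite[(1)]{HL}. The theorem of \cite{TW} has the following further generality, which we shall use.
\begin{enumerate}
\item It holds for any compact connected group with torsion-free fundamental group acting on $\liem$, and for any determinant line bundle of positive level. The level then replaces $k\langle\cdot,\cdot\rangle$.
\item Twisting by the line bundle defined by a character $\psi$ at a point of $X$ multiplies each term by $e^{2\pi i\psi(\xi)}$.
\item The variable $u$ may be replaced by independent variables on the irreducible summands of $\liem^\CC$.
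\end{enumerate}

In general, let $\Gamma$ be the torsion subgroup of $\pi_1H$. Choose a complement to it, and let $\tilde\Lambda\subset\Lambda$ be the preimage of this complement, so that $\Lambda/\tilde\Lambda\cong\Gamma$.

\begin{proposition}\label{prop:index}
Let $d_0\in\Lambda$. There is a neutral vector bundle $\cF$, of constant rank $m>0$ on the components $\Bun_d$ with $d\equiv d_0\bmod\tilde\Lambda$, such that for every $W$-invariant $\vartheta\in\liet$,
\[
\sum_{d\equiv d_0}e^{2\pi i\langle\vartheta,d\rangle}\,\mathrm{Ind}_u(\fM_d,\cL^k\otimes\cF)
=\frac{m}{|W|\,|\Gamma|^2}\sum_\xi e^{-2\pi i\langle\mu_\xi,d_0\rangle}\,\Theta(\xi)^{g-1}.
\]
The sum runs over the regular $\xi\in\liet/\tilde\Lambda$ with $\mu_\xi:=\Phi(\xi)-\rho-\vartheta\in\tilde\Lambda^*$. For large $k$ this is an identity of functions of $u\in[0,1)$.
\end{proposition}

\begin{proof}
Let $\tilde H\to H$ be the cover with lattice $\tilde\Lambda$. Embed its kernel $\Gamma$ in a compact torus $S$, and put
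\[
\hat H=(\tilde H\times S)/\Gamma,\qquad\bar S=S/\Gamma .
\]
The lattice $\hat\Lambda$ of $\hat H$ consists of the pairs in $\Lambda\times\Lambda_{\bar S}$ with the same class in $\Gamma$, and $\pi_1\hat H$ is torsion-free. Choose $\bar d$ with $(d_0,\bar d)\in\hat\Lambda$, and choose a faithful representation of $\bar S$, with trace form $B'$. Let $\cL'$ be the determinant line bundle of this representation, formed using $K^{1/2}$ and twisted by the character $B'(\bar d,\cdot)$.

The central torus $S$ acts trivially on $\cL'$ exactly on the components whose $\bar S$-degree is $\bar d$. These components map bijectively to the $\Bun_d$ with $d\equiv d_0$. The fibres are $S^\CC$-gerbes over abelian varieties on which $\cL'$ is ample, with Euler characteristic $N^g$, where $N$ is the Gram determinant of $B'$ on $\Lambda_S$. So the direct image $\cF$ of $\cL'$ is a vector bundle of rank $m=N^g$ on these $\Bun_d$, and it is zero elsewhere. It is neutral. Indeed, a central element of a subgroup as in the definition lifts to $\tilde H^\CC$. The lift is an automorphism of every $\hat H^\CC$-bundle over $E$, and it acts trivially on $\cL'$.

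Put $\zeta=\vartheta/k$. The central element $\exp(2\pi i\zeta)$ acts on $\cL^k$ over $\Bun_d$ by $e^{-2\pi i\langle\vartheta,d\rangle}$, and only the part of total central weight zero has cohomology. So inserting the factor $e^{2\pi i\langle\vartheta,d\rangle}$ amounts to replacing $u$ by $ue^{2\pi i\beta(\zeta)}$ on the weight space of $\beta$.

Now apply \eqref{eq:TW} to $\hat H$ and $\cL^k\otimes\cL'$, and translate the variable by $\zeta$. The result is $|W|^{-1}$ times a sum over the pairs $(\xi,\eta)$ modulo $\hat\Lambda$ with $\xi$ regular and $(\mu_\xi,B'\eta)\in\hat\Lambda^*$. The summand is
\[
e^{2\pi iB'(\bar d,\eta)}\big(N\Theta(\xi)\big)^{g-1}=e^{-2\pi i\langle\mu_\xi,d_0\rangle}\big(N\Theta(\xi)\big)^{g-1}.
\]
We may sum modulo $\tilde\Lambda\times\Lambda_S$ instead and divide by $|\Gamma|$. For each $\xi$ with $\mu_\xi\in\tilde\Lambda^*$, there are $N/|\Gamma|$ choices of $\eta$ modulo $\Lambda_S$. This gives the stated identity of power series.

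For large $k$ only finitely many $d$ contribute, and the left side converges for $|u|<1$ by Proposition \ref{prop:volume}. The right side is real analytic on $(-1,1)$. So the two functions agree.
\end{proof}

\subsection{The limit of large level}

\begin{proof}[Proof of Theorem A]
Fix $t$ and put $u=e^{-2\pi t/k}$ in Proposition \ref{prop:index}. Constants may depend on $t$ but not on $k$. Translating $\xi$ by an element of $\Lambda_{\ad}$ does not change $\Theta(\xi)$, and it changes $\mu_\xi$ by an integral combination of entries of $\Delta$. So the summand is $\Lambda_{\ad}$-periodic. The sum is thus $|\Lambda_{\ad}/\tilde\Lambda|=|Z||\Gamma|$ times the sum over the cell
\[
-\tfrac12<\gamma_i(\xi)\leq\tfrac12,\qquad i=1,\dots,r.
\]
We index the latter sum by $v=\Phi(\xi)\in\rho+\vartheta+\tilde\Lambda^*$.

Let us bound the terms. By \eqref{eq:Phi'} we have $\Phi'\leq Ck$. Since $\langle v,\alpha^\vee\rangle\in\ZZ$, the point $v$ is at a definite distance from the images of the affine walls. Hence $\|\alpha(\xi)\|\geq c/k$ for $\alpha\in R$, where $\|\cdot\|$ is the distance to $\ZZ$. So the factor of the denominator of $\Theta(\xi)$ belonging to any $\gamma\in\Delta$ is at least $c\,(k^{-1}+\|\gamma(\xi)\|)$. Both $\gamma_i$ and $-\gamma_i$ occur in $\Delta$, and $k\xi-v$ is bounded on the cell. Therefore
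\[
k^{-\dim G}\,\Theta(\xi)\leq C\prod_{\gamma\in\Delta}\big(1+k\|\gamma(\xi)\|\big)^{-1}\leq C'\prod_{i=1}^r\big(1+|\gamma_i(v)|\big)^{-2}.
\]
The right side is summable over $v$, and so is its power $g-1$.

As $k\to\infty$, we have $k(1-ue^{2\pi i\beta(x)/k})\to2\pi(t-i\beta(x))$, and $\Phi(x/k)\to\Psi_t(x)$ together with its derivative, locally uniformly in $x$. For fixed $v$ it follows that $k\Phi^{-1}(v)\to\Psi_t^{-1}(v)$. For large $k$ the point $\Phi^{-1}(v)$ lies in the cell, and it is regular exactly when $v$ lies on no wall of $W$. In that case $v$ is $W$-conjugate to a unique $\mu+\rho$ with $\mu$ dominant, and comparison with \eqref{eq:D} gives
\[
k^{-\dim G}\,\Theta(\Phi^{-1}(v))\longrightarrow(2\pi)^{-2\dim G}D_t(\mu)^{-2}.
\]
The phases are $W$-invariant. Dominated convergence and Proposition \ref{prop:volume} now yield
\[
\sum_{d\equiv d_0}e^{2\pi i\langle\vartheta,d\rangle}V_d(t)=\frac{|Z|}{|\Gamma|}\sum_{\substack{\mu\in\vartheta+\tilde\Lambda^*\\ \text{dominant}}}e^{-2\pi i\langle\mu-\vartheta,d_0\rangle}D_t(\mu)^{2-2g}.
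\]
Every unitary character of $\pi_1H$ has the form $\chi(d)=e^{2\pi i\langle\mu_1+\vartheta,d\rangle}$, with $\mu_1\in\tilde\Lambda^*$ and $\vartheta$ invariant under $W$. Multiply the last identity by $e^{2\pi i\langle\mu_1,d_0\rangle}$ and sum over $d_0\in\Lambda/\tilde\Lambda$. On the right only the dominant $\mu\in\mu_1+\vartheta+\Lambda^*$ survive, and these form $P_\chi$.
\end{proof}

\begin{remark}
By Fourier inversion, Theorem A determines each $V_d(t)$, and hence the distribution of $f$ on each $\M_{G,d}$. This distribution does not depend on the complex structure of $X$. As all the terms are positive, $V_d(t)\leq V_0(t)$ for every $d$. The formula does not separate components of the same topological type, and it does not see components of dimension less than $n$.
\end{remark}

\section{Tempered representations and the limit $t\to0$}

\subsection{Vogan's parameter}\label{sec:vogan}

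Let $\mu\in\widehat H$ and put $v=\mu+\rho$. The function
\[
h(y)=\tfrac12\sum_{\beta\in\Pi^+}|\beta(y)|
\]
is the support function of the zonotope $\mathcal Z=\sum_{\beta\in\Pi^+}[-\frac12,\frac12]\beta$. Let $\lambda=\lambda(\mu)$ be the point where $\frac12|x-v|^2+h(x)$ attains its minimum. It is dominant, because $h$ is $W$-invariant. It is characterised by the conditions
\[
b:=v-\lambda\in\mathcal Z,\qquad\langle b,\lambda\rangle=h(\lambda).
\]

Vogan's parameter of $\mu$ can be described as follows \cite{vogan,SV}. Choose a closed chamber of $\Delta$ containing $\mu+2\rho$, and let $\rho_{\lieg}$ be the half-sum of the corresponding positive entries of $\Delta$. The parameter is the point of that chamber closest to $\mu+2\rho-\rho_{\lieg}$.

\begin{lemma}\label{lem:vogan}
The point $\lambda(\mu)$ is Vogan's parameter of $\mu$.
\end{lemma}

\begin{proof}
Since $\lambda$ is dominant, $\rho$ is a subgradient of $\frac12\sum_{R^+}|\alpha|$ at $\lambda$. Hence $\mu+2\rho-\lambda=b+\rho$ is a subgradient of $h_{\lieg}:=\frac14\sum_\Delta|\gamma|$ at $\lambda$. So $\lambda$ minimises $\frac12|x-\mu-2\rho|^2+h_{\lieg}(x)$. As $h_{\lieg}$ is invariant under the Weyl group of $\Delta$, the minimum lies in the chosen chamber. On that chamber $h_{\lieg}=\langle\rho_{\lieg},\cdot\rangle$, and the lemma follows.
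\end{proof}

Let $\sigma=\{y:h(y)=\langle b,y\rangle\}$ be the normal cone of $\mathcal Z$ at $b$. It contains $\lambda$. Let $U$ be its span and let $a$ be a point of its relative interior. Choose $\Pi^+$ so that $\beta(a)\geq0$ for all $\beta\in\Pi^+$. The point $b$ lies in the relative interior of the face of $\mathcal Z$ exposed by $a$. Hence
\begin{equation}\label{eq:b}
b=\sum_{\beta\in\Pi^+}c_\beta\beta,\qquad c_\beta=\tfrac12\ \text{ if }\beta(a)>0,\qquad|c_\beta|<\tfrac12\ \text{ if }\beta(a)=0.
\end{equation}
It follows that $U$ is the common kernel of the $\beta$ with $\beta(a)=0$, and that $\sigma$ is cut out in $U$ by the inequalities $\beta\geq0$ for the remaining $\beta\in\Pi^+$.

Divide the list $\Delta$ into three parts:
\[
\Delta_1=\{\gamma(\lambda)\neq0\},\qquad\Delta_2=\{\gamma(\lambda)=0,\ \gamma|_U\neq0\},\qquad\Delta_3=\{\gamma|_U=0\}.
\]
The zero weights belong to $\Delta_3$. Define
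\[
e(\mu):=\codim U+\tfrac12|\Delta_2|+|\Delta_3| .
\]
We shall need the following observation:
\begin{equation}\label{eq:pos}
\text{if }\alpha\in R^+\text{ and }\alpha(\lambda)=0,\text{ then }\alpha\geq0\text{ on }\sigma.
\end{equation}
Indeed, $\langle b,\alpha^\vee\rangle=\langle v,\alpha^\vee\rangle>0$, and for $y\in\sigma$ we have $\langle b,y\rangle=h(s_\alpha y)\geq\langle b,s_\alpha y\rangle$.

\subsection{The solutions for small $t$}

\begin{proposition}\label{prop:small}
For small $t$, uniformly in $\mu\in\widehat H$, the solution of \eqref{eq:bethe} satisfies $x=\lambda(\mu)+O(\sqrt t)$, and
\[
D_t(\mu)^2\asymp t^{e(\mu)}\prod_{\gamma\in\Delta_1}|\gamma(\lambda)| .
\]
Moreover, the limit $c(\mu):=\lim_{t\to0}t^{-e(\mu)/2}D_t(\mu)$ exists and is positive.
\end{proposition}

\begin{proof}
We first explain why all constants are uniform. Let $U_\lambda$ be the common kernel of the $\beta\in\Pi$ vanishing at $\lambda$. By \eqref{eq:b}, the projection of $b$ to $U_\lambda$ takes finitely many values. Its projection to $U_\lambda^\perp$ is bounded and equals that of $v$, which lies in a discrete set because $U_\lambda$ is rational. So $b$ takes finitely many values, and we fix $a$ and the $c_\beta$ for each of them. Then $\lambda=v-b$ lies in finitely many cosets of $\Lambda^*$. Hence the non-zero numbers $|\gamma(\lambda)|$ are bounded away from zero.

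Put $z=x-\lambda$. Equation \eqref{eq:bethe} becomes
\begin{equation}\label{eq:z}
z=\sum_{\beta\in\Pi^+}p_\beta\,\beta,\qquad p_\beta=c_\beta-\frac1\pi\arctan\frac{\beta(x)}t .
\end{equation}
If $c_\beta=\frac12$, then $p_\beta>0$ and $\beta(z)p_\beta\leq\beta(x)p_\beta\leq t/\pi$. If $|c_\beta|<\frac12$, then $\beta(z)=\beta(x)$ and $\beta(z)p_\beta\leq Ct-c|\beta(x)|$. Pairing \eqref{eq:z} with $z$ therefore gives
\[
|z|^2+c\sum_{\beta\in\Pi^+\cap\Delta_3}|\beta(x)|\leq Ct .
\]
So $z=O(\sqrt t)$, and the component of $x$ orthogonal to $U$ is $O(t)$. In particular $|\gamma(x)|\asymp|\gamma(\lambda)|$ on $\Delta_1$, while $\gamma(x)=O(\sqrt t)$ on $\Delta_2$ and $\gamma(x)=O(t)$ on $\Delta_3$.

We turn to the lower bounds. Pairing \eqref{eq:z} with $a$ shows that $p_\beta=O(\sqrt t)$ whenever $\beta(a)>0$, since all these terms are positive. This means that $\beta(x)\geq c\sqrt t$ for those $\beta$.

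Let $\alpha\in R^+\cap\Delta_2$. By \eqref{eq:pos} and Farkas' lemma, $\alpha$ agrees on $U$ with a non-zero combination, with non-negative coefficients, of the $\beta$ with $\beta(a)>0$. Hence $\alpha(x)\geq c\sqrt t-O(t)$.

Let $\alpha\in R\cap\Delta_3$. By \eqref{eq:hess}, the map $\Psi_t$ is $(C/t)$-Lipschitz. Since $\Psi_t(x)-\Psi_t(s_\alpha x)=v-s_\alpha v$ is bounded away from zero, $|\alpha(x)|\geq ct$.

Thus the factor of the numerator of \eqref{eq:D} belonging to $\gamma$ is comparable to $|\gamma(\lambda)|$, $\sqrt t$ or $t$, according as $\gamma$ lies in $\Delta_1$, $\Delta_2$ or $\Delta_3$. In \eqref{eq:hess}, the coefficients of the $\beta$ in $\Delta_1$ and $\Delta_2$ are bounded, and those of the $\beta$ in $\Delta_3$ are comparable to $1/t$. The latter span $U^\perp$, so $\det\Psi_t'(x)\asymp t^{-\codim U}$. This proves the estimate.

Finally, $\arctan$ is globally subanalytic, and hence so is the function $t\mapsto t^{-e(\mu)/2}D_t(\mu)$. It is therefore monotone near $0$, and its limit exists.
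\end{proof}

\subsection{The Plancherel measure}

From now on $G$ is linear. An irreducible tempered representation $\pi$ is a summand of a representation induced from a cuspidal parabolic subgroup $MAN$. The inducing data are a discrete series representation of $M$, with Harish-Chandra parameter $\lambda_\pi$, and a unitary character $e^{i\nu_\pi}$ of $A$. A given $H$-type $\mu$ occurs in finitely many of these series. By Vogan's theory \cite{vogan,voganbook} and Lemma \ref{lem:vogan}, if $\mu$ occurs in $\pi$ then
\begin{equation}\label{eq:lowest}
|\lambda_\pi|\leq|\lambda(\mu)|.
\end{equation}
Equality holds exactly when $\pi\in\widehat G_\mu$, and in that case the multiplicity $[\pi:\mu]$ is one.

For $s>0$, put
\[
I(s)=\int_{\widehat G}[\pi:\mu]\,e^{s(|\lambda_\pi|^2-|\nu_\pi|^2)/2}\,d\Pl(\pi).
\]
Up to the factor $\vol H$, this is the trace at a point of the heat kernel of the shifted Casimir operator, acting on the homogeneous bundle over $G/H$ defined by $\mu$. Bismut's formula for the identity element \cite[Theorem 6.1.1]{bismut}, combined with Weyl's integration and character formulas, reads
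\begin{equation}\label{eq:bismut}
I(s)=\frac{(2\pi s)^{-\dim G/2}}{\vol T}\int_{\liet^+}\prod_{\alpha\in R^+}\alpha(y)\prod_{\beta\in\Pi^+}\frac{\beta(y)/2}{\sinh(\beta(y)/2)}\sum_{w\in W}\det(w)\,e^{\langle wv,y\rangle-|y|^2/2s}\,dy .
\end{equation}
Here $\liet^+$ is the dominant chamber of $H$. The following estimate should be compared with \cite{SST}.

\begin{proposition}\label{prop:heat}
As $s\to\infty$, we have $I(s)\asymp e^{s|\lambda|^2/2}\,s^{-e(\mu)/2}$.
\end{proposition}

\begin{proof}
On $\liet^+$, the character of $\mu$ evaluated at $e^y$ is comparable to $e^{\langle\mu,y\rangle}$. So the alternating sum of the $e^{\langle wv,y\rangle}$ is comparable to $e^{\langle v,y\rangle}\prod_{R^+}\alpha(y)/(1+\alpha(y))$. Also, $(\beta/2)/\sinh(\beta/2)\asymp(1+|\beta|)e^{-|\beta|/2}$. Completing the square, we get
\[
e^{-s|\lambda|^2/2}I(s)\asymp s^{-\dim G/2}\int_{\liet^+}Q(y)\,e^{-q(y)}\,e^{-|y-s\lambda|^2/2s}\,dy,
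\]
where
\[
Q(y)=\prod_{\alpha\in R^+}\frac{\alpha(y)^2}{1+\alpha(y)}\prod_{\beta\in\Pi^+}\big(1+|\beta(y)|\big),\qquad q(y)=h(y)-\langle b,y\rangle .
\]

Write $y=s\lambda+\sqrt s\,y'+y''$ with $y'\in U$ and $y''\in U^\perp$, and put $\kappa=\frac12|\Delta_1|+\frac14|\Delta_2|$. By \eqref{eq:b}, $q(y)\geq c|y''|$. For $s\geq1$ we have
\[
Q(y)\leq Cs^\kappa\big(1+|y'|+|y''|\big)^{\dim G}.
\]
So the integral is at most $Cs^{\kappa+\dim U/2}$.

For the lower bound, restrict $y'$ to a small ball around $a$ in $U$. Restrict $y''$ to a small ball around the projection of $\rho$ to $U^\perp$. Let $\alpha\in R^+$. If $\alpha\in\Delta_1$ it is positive at $\lambda$. If $\alpha\in\Delta_2$ it is positive at $y'$, by \eqref{eq:pos}. If $\alpha\in\Delta_3$ it is positive at $y''$. So for large $s$ this region lies in $\liet^+$, and $Q\geq cs^\kappa$ on it. The function $q$ is bounded there, because $s\lambda+\sqrt s\,y'\in\sigma$. Hence the integral is at least $cs^{\kappa+\dim U/2}$.

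Since $\dim G=r+|\Delta_1|+|\Delta_2|+|\Delta_3|$, we have $\kappa+\frac12\dim U-\frac12\dim G=-\frac12e(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
By \eqref{eq:lowest}, the series outside $\widehat G_\mu$ make an exponentially small contribution to $e^{-s|\lambda|^2/2}I(s)$. Proposition \ref{prop:heat} with $s=1/t$ therefore gives
\[
J(t):=\int_{\widehat G_\mu}e^{-|\nu_\pi|^2/2t}\,d\Pl(\pi)\asymp t^{e(\mu)/2}.
\]
Let $P(t)=\Pl\{\pi\in\widehat G_\mu:|\nu_\pi|^2\leq t\}$. Then
\[
e^{-1/2}P(t)\leq J(t)\leq P(At)+e^{-A/4}J(2t)
\]
for every $A>0$. Taking $A$ large, we obtain $P(t)\asymp t^{e(\mu)/2}$. By Proposition \ref{prop:small}, $D_t(\mu)\asymp P(t)$.

The atoms of the Plancherel measure are the discrete series representations. So $e(\mu)=0$ if $\pi_\mu$ is one of them, and otherwise $D_t(\mu)\to0$. If $e(\mu)=0$, then $\Delta=\Delta_1$ is the root system of $\lieg^\CC$, and $\lambda$ is the Harish-Chandra parameter of $\pi_\mu$. In this case $x\to\lambda$ and $\Psi_t'(x)\to1$, so
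\[
D_t(\mu)\longrightarrow\frac1{\vol T}\prod_{\gamma\in\Delta,\ \gamma(\lambda)>0}\frac{\gamma(\lambda)}{2\pi}.
\]
This is Harish-Chandra's formula for the formal degree. The normalisation can be confirmed from \eqref{eq:bismut}: Laplace's method at $y=s\lambda$ shows that $e^{-s|\lambda|^2/2}I(s)$ has the same limit.
\end{proof}

\section{Volume growth of the space of representations}

By the proof of Theorem B, $e(\mu)$ is the exponent with which the Plancherel measure of a ball around $\pi_\mu$ shrinks with its radius. We can now state Theorem C precisely.

\begin{theorem}\label{thm:growth}
Let $G$ be linear and put $\ell=(g-1)\delta(G)$. Then $\delta(G)=\max_\mu e(\mu)$, and as $A\to\infty$,
\[
\int_{\{f\leq A\}}\frac{\omega^n}{n!}\ \sim\ \frac{|Z|}{\ell!}\Big(\sum_{e(\mu)=\delta(G)}c(\mu)^{2-2g}\Big)A^\ell .
\]
\end{theorem}

\begin{proof}
Consider a series induced from a cuspidal parabolic subgroup with split part $\mathfrak a'$. Its Plancherel density is a product of factors of rank one, indexed by the positive indivisible roots $\alpha$ of $(\lieg,\mathfrak a')$. Near $\nu=0$ each factor is comparable to $1$ or to $\langle\alpha,\nu\rangle^2$ \cite{HC,KS}. For the spherical principal series the second case always occurs. The space $\mathfrak a'$ lies in a maximal split subspace, and its roots are restrictions of restricted roots. Hence $e(\mu)\leq\delta(G)$, with equality for the trivial $H$-type.

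By Proposition \ref{prop:small}, and because $\lambda(\mu)-\mu$ is bounded,
\[
t^{\ell}D_t(\mu)^{2-2g}\leq C\prod_{i=1}^r\big(1+|\gamma_i(\mu)|\big)^{-2}
\]
for all $\mu$ and all small $t$. Theorem A and dominated convergence give
\[
\lim_{t\to0}t^\ell\sum_dV_d(t)=|Z|\sum_{e(\mu)=\delta(G)}c(\mu)^{2-2g}.
\]
Karamata's Tauberian theorem completes the proof.
\end{proof}

\begin{example}
Let $G=\SL(2,\RR)$, and let $y=\beta(x)$ for the positive weight $\beta$ of $\liem^\CC$. Equation \eqref{eq:bethe} is $4y+\frac2\pi\arctan(y/t)=\mu$. Integrating Theorem A over $\chi$ gives
\[
V_d(t)=8\,(128\pi^4)^{g-1}\int_\RR e^{8\pi idy}\Big(\frac{t+iy}{t-iy}\Big)^{2d}\Big(1+\frac{t}{2\pi(t^2+y^2)}\Big)^g\frac{dy}{(t^2+y^2)^{g-1}} .
\]
For $d\geq0$ the only possible pole in the upper half-plane is at $y=it$, and it has order $2g-1-2d$. So $V_d=0$ for $d\geq g$, as the Milnor--Wood inequality requires. For $d=g-1$ the residue gives
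\[
V_{g-1}(t)=2^{2g}\,e^{-8\pi(g-1)t}\,(\pi/t)^{3g-3}.
\]
This agrees with the Duistermaat--Heckman formula for the $2^{2g}$ Teichm\"uller components of \cite{hitchin}. Each is a vector space of dimension $3g-3$ on which the circle acts with weight two, and on which $f$ has minimum $8\pi(g-1)$.
\end{example}

\begin{example}
Let $G=\Sp(2p,2q)$ with $p\geq q$, whose moduli space is connected \cite{GO}. Its weighted volume is $2\sum_\mu D_t(\mu)^{2-2g}$. The sum runs over the pairs of sequences of integers $a_1>\dots>a_p>0$ and $b_1>\dots>b_q>0$. Equation \eqref{eq:bethe} consists of
\[
4(p+q+1)\,x_i+\frac1\pi\sum_{j=1}^q\Big(\arctan\frac{x_i-y_j}t+\arctan\frac{x_i+y_j}t\Big)=a_i
\]
and of the equations obtained by exchanging $(x,a,p)$ with $(y,b,q)$. Here $\delta(G)=q(2q+1)$. So the volume of $\{f\leq A\}$ grows like $A^{(g-1)q(2q+1)}$, with an exponent that does not depend on $p$.
\end{example}

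\begin{thebibliography}{99}

\bibitem{AGP} J. E. Andersen, S. Gukov, D. Pei, The Verlinde formula for Higgs bundles, arXiv:1608.01761.

\bibitem{BT} E. Bedford, B. A. Taylor, A new capacity for plurisubharmonic functions, \textsl{Acta Math.} \textbf{149} (1982), 1--40.

\bibitem{bismut} J.-M. Bismut, \textsl{Hypoelliptic Laplacian and Orbital Integrals}, Annals of Mathematics Studies 177, Princeton University Press, 2011.

\bibitem{cao} S. Cao, On the asymptotics of the volume of Hitchin moduli spaces, arXiv:2609.09795.

\bibitem{CHS} S. M. Chiarello, T. Hausel, A. Szenes, An enumerative approach to $P=W$, arXiv:2002.08929.

\bibitem{GGM} O. Garc\'ia-Prada, P. B. Gothen, I. Mundet i Riera, The Hitchin--Kobayashi correspondence, Higgs pairs and surface group representations, arXiv:0909.4487.

\bibitem{GO} O. Garc\'ia-Prada, A. G. Oliveira, Connectedness of the moduli of $\Sp(2p,2q)$-Higgs bundles, \textsl{Quart. J. Math.} \textbf{65} (2014), 931--956.

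\bibitem{goldman} W. M. Goldman, The symplectic nature of fundamental groups of surfaces, \textsl{Adv. Math.} \textbf{54} (1984), 200--225.

\bibitem{GP} S. Gukov, D. Pei, Equivariant Verlinde formula from fivebranes and vortices, arXiv:1501.01310.

\bibitem{HL} D. Halpern-Leistner, The equivariant Verlinde formula on the moduli of Higgs bundles, with an appendix by C. Teleman, arXiv:1608.01754.

\bibitem{HLH} D. Halpern-Leistner, A. Fernandez Herrero, The structure of the moduli of gauged maps from a smooth curve, arXiv:2305.09632.

\bibitem{HC} Harish-Chandra, Harmonic analysis on real reductive groups III, \textsl{Ann. of Math.} \textbf{104} (1976), 117--201.

\bibitem{HMP} T. Hausel, A. Mellit, D. Pei, Mirror symmetry with branes by equivariant Verlinde formulae, arXiv:1712.04408.

\bibitem{hitchin} N. J. Hitchin, The self-duality equations on a Riemann surface, \textsl{Proc. London Math. Soc.} (3) \textbf{55} (1987), 59--126.

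\bibitem{KS} A. W. Knapp, E. M. Stein, Intertwining operators for semisimple groups II, \textsl{Invent. Math.} \textbf{60} (1980), 9--84.

\bibitem{lerman} E. Lerman, Symplectic cuts, \textsl{Math. Res. Lett.} \textbf{2} (1995), 247--258.

\bibitem{liu} K. Liu, Heat kernel and moduli space, \textsl{Math. Res. Lett.} \textbf{3} (1996), 743--762.

\bibitem{MNS} G. Moore, N. Nekrasov, S. Shatashvili, Integrating over Higgs branches, \textsl{Comm. Math. Phys.} \textbf{209} (2000), 97--121.

\bibitem{nitsure} N. Nitsure, Moduli space of semistable pairs on a curve, \textsl{Proc. London Math. Soc.} (3) \textbf{62} (1991), 275--300.

\bibitem{quillen} D. Quillen, Determinants of Cauchy--Riemann operators over a Riemann surface, \textsl{Funct. Anal. Appl.} \textbf{19} (1985), 31--34.

\bibitem{SV} S. A. Salamanca-Riba, D. A. Vogan, On the classification of unitary representations of reductive Lie groups, \textsl{Ann. of Math.} \textbf{148} (1998), 1067--1133.

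\bibitem{schmitt} A. H. W. Schmitt, \textsl{Geometric Invariant Theory and Decorated Principal Bundles}, European Mathematical Society, 2008.

\bibitem{SST} S. Shen, Y. Song, X. Tang, Heat kernel, large-time behavior, and representation theory, preprint, 2025.

\bibitem{simpson} C. T. Simpson, Moduli of representations of the fundamental group of a smooth projective variety II, \textsl{Publ. Math. IH\'ES} \textbf{80} (1994), 5--79.

\bibitem{TW} C. Teleman, C. T. Woodward, The index formula for the moduli of $G$-bundles on a curve, \textsl{Ann. of Math.} \textbf{170} (2009), 495--527.

\bibitem{vogan} D. A. Vogan, The algebraic structure of the representation of semisimple Lie groups I, \textsl{Ann. of Math.} \textbf{109} (1979), 1--60.

\bibitem{voganbook} D. A. Vogan, \textsl{Representations of Real Reductive Lie Groups}, Birkh\"auser, 1981.

\bibitem{witten} E. Witten, On quantum gauge theories in two dimensions, \textsl{Comm. Math. Phys.} \textbf{141} (1991), 153--209.

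\bibitem{YY} C. N. Yang, C. P. Yang, Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction, \textsl{J. Math. Phys.} \textbf{10} (1969), 1115--1122.

\end{thebibliography}
\end{document}
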